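\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Assumptions}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}

\begin{document}
\title{PATHWISE NON-UNIQUENESS FOR MULTISCALE DIFFUSIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study pathwise uniqueness for $dX=\sigma(X)\,dW$ in $\R^d$, where $\sigma$ is a uniformly
elliptic square matrix. In one dimension H\"older continuity of order $1/2$ is sufficient. We
show that, for every $d\ge2$, no H\"older exponent below one is sufficient. More precisely, a
modulus of continuity $\rho$ guarantees pathwise uniqueness if and only if
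$\int_0 r\rho(r)^{-2}\,dr=\infty$. We also find the exact condition when $\sigma$ is scalar or
orthogonal, and we construct a time-independent drift, of every negative order of regularity,
for which pathwise uniqueness fails with additive noise. The coefficients oscillate on
infinitely many scales, and the proofs homogenize the difference of two solutions.
\end{abstract}

\section{Introduction}\label{sec:intro}

A stochastic differential equation is commonly regarded as a rule which turns a path of the
noise into a trajectory. Strong numerical methods and the theory of stochastic flows both
depend on this point of view, and it is pathwise uniqueness which justifies it \cite{YW}. The
purpose of this paper is to determine how much continuity is needed for pathwise uniqueness in
the equation
\begin{equation}\label{e:main}
dX_t=\sigma(X_t)\,dW_t,\qquad X_0=x\in\R^d,
\end{equation}
where $W$ is a standard Brownian motion in $\R^d$ and $\sigma\sigma^T$ is bounded and uniformly
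positive definite.

Continuity of $\sigma$ is enough for uniqueness in law \cite{SV}. When $d=1$, pathwise
uniqueness holds if $\sigma$ is H\"older continuous of order $1/2$ \cite{YW}, and Barlow
\cite{Bar} showed that it can fail for every smaller exponent. When $d\ge2$ the classical
sufficient condition, due to Watanabe and Yamada \cite{WY}, is that $\sigma$ have a modulus of
continuity $\rho$ with
\begin{equation}\label{e:WY}
\int_0^1\frac{r\,dr}{\rho(r)^2}=\infty .
\end{equation}
This allows $\rho(r)=r\sqrt{\log(1/r)}$, but no H\"older exponent below one. The
counterexamples in \cite{WY} and in Swart \cite{Sw} which show that \eqref{e:WY} is close to
optimal have a coefficient vanishing at the starting point, and it is uniqueness in law that
fails in them. They say nothing about elliptic equations, and ellipticity is known to help. It
removes all continuity requirements from a bounded drift \cite{Zv,Ver}, and it allows Lipschitz
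continuity of $\sigma$ to be replaced by one derivative in $L^d$ \cite{Zh,Kr}. It is thus a
natural and old question whether the one-dimensional theorem extends to uniformly elliptic
equations, for at least some exponent in $[1/2,1)$. We know of no earlier answer for any
exponent in this range.

Two related phenomena are known. In the Kraichnan model of turbulent transport, particles which
start together and feel the same H\"older velocity field may separate; see Gaw\c{e}dzki and
Vergassola \cite{GV} and Le Jan and Raimond \cite{LJR}. That model has infinitely many Brownian
motions, with fresh ones acting at each spatial scale, whereas \eqref{e:main} has only $d$. For
additive noise, Hess-Childs and Rowan \cite{HR} have constructed time-dependent drifts, of
arbitrarily small negative regularity, for which pathwise uniqueness fails.

Our starting point is an idea from statistics. Pavliotis and Stuart \cite{PS} studied parameter
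estimation for a diffusion in a rapidly oscillating potential. They showed that the path obeys
the original equation when read on the finest scale, but that its increments over times between
the fast and the slow scale are those of the homogenized equation, with new Gaussian
innovations. Their tool is the It\^o formula, applied to the solution of a Poisson equation. We
apply this idea to the difference of two solutions of \eqref{e:main}. On the intermediate time
scale each oscillating mode of $\sigma$ acts on the difference like a new Brownian motion, so
that $d$ noises can imitate the infinitely many noises of the Kraichnan model.

A typical example is the planar system
\begin{equation}\label{e:example}
dX_1=e^{f(X_2)}\,dW_1,\qquad dX_2=e^{f(X_1)}\,dW_2,
\end{equation}
with $f$ a lacunary cosine series. If each coefficient depended on its own coordinate instead,
then H\"older continuity of order $1/2$ would give pathwise uniqueness. In informal terms we
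prove the following; exact statements are in section \ref{sec:results}.

\begin{theorem}
In every dimension $d\ge2$ there is a uniformly elliptic $\sigma$, H\"older continuous of every
order below one, for which \eqref{e:main} has no strong solution from any starting point.
\end{theorem}

\begin{theorem}
For $d\ge2$, condition \eqref{e:WY} cannot be weakened at all, even for diagonal coefficients
arbitrarily close to the identity.
\end{theorem}

Several ingredients are borrowed. Coefficients with infinitely many scales were used in this
problem by Barlow \cite{Bar}, and homogenization across infinitely many scales underlies the
work of Armstrong and Vicol \cite{AV} on anomalous diffusion. Adding a corrector to a test
function goes back to \cite{PSV}, and the use of the logarithm of a norm to measure growth in a
linear SDE to \cite{Kh}.

Section \ref{sec:coeff} introduces the coefficients and explains the mechanism, and section
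\ref{sec:results} states the theorems. Section \ref{sec:prelim} gathers the basic estimates and
formulates two propositions about a pair of solutions. These are proved in section
\ref{sec:props}, and the theorems in section \ref{sec:proofs}. We close, in section
\ref{sec:conc}, with some open questions.

We write $|\cdot|$ for the Euclidean norm of a vector or matrix,
$P:P'=\mathrm{tr}(P^TP')$ and $u\otimes v=uv^T$. Periodic means $2\pi$-periodic in each
coordinate. A solution of \eqref{e:main} is a continuous process adapted to a filtration for
which $W$ is a Brownian motion; it is strong if it is adapted to the completed filtration of
$W$. The following conditions, met by every nonzero concave modulus, are in force throughout.

\begin{assumptions}\label{a:1}
The modulus $\rho:[0,\infty)\to[0,\infty)$ satisfies:
\begin{itemize}
\item $\rho$ is continuous and nondecreasing, $\rho(0)=0$, and $\rho(r)>0$ for $r>0$;
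\item $\rho(r)/r$ is nonincreasing.
\end{itemize}
\end{assumptions}

\section{The Coefficients}\label{sec:coeff}

Let $\theta\in(1,2)$ and let $N_0,N_1,\dots$ be positive integers with $N_{j+1}\ge4N_j$. Put
\begin{equation}\label{e:f}
f(s)=\sum_{j\ge0}a_j\cos(N_js),\qquad a_j=\frac{\theta^j}{N_j},\qquad
A=\sum_{j\ge0}a_j\le\frac2{N_0}.
\end{equation}
Given constant matrices $M_1,\dots,M_d$, let
$$F(x)=\sum_{k=1}^df(x_k)M_k .$$
We use five cases. In the first four $\sigma=\exp F$.
\begin{enumerate}
\item[(a)] $d=2$, $M_1=e_2\otimes e_2$, $M_2=e_1\otimes e_1$. This is \eqref{e:example}.
\item[(b)] $d\ge3$ and $M_k=I$. Then $\sigma$ is scalar.
\item[(c)] $d=3$ and $M_kv=e_k\times v$. Then $\sigma$ is orthogonal.
\item[(d)] $d=2$, and $M_1=M_2$ is either $I$ or the rotation through a right angle. Then
$\sigma$ is scalar or orthogonal, respectively.
\item[(e)] $d=2$, $M_1=e_2\otimes e_1$, $M_2=e_1\otimes e_2$, and $\sigma=(I-F)^{-1}$.
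\end{enumerate}
We set $p=2$ in case (d) and $p=1$ otherwise. The size of a separation $z\ne0$ is measured by
$$
\psi(z)=\tfrac16\log(z_1^2+z_2^2)+\tfrac16\log(z_1^4+z_2^4)\quad\mbox{in cases (a), (e)},
$$
and by $\psi(z)=\log|z|$ in the other cases.

Let $X$ and $X+Z$ be two solutions driven by the same $W$. Then
\begin{equation}\label{e:pair}
dX=\sigma(X)\,dW,\qquad dZ=S(X,Z)\,dW,\qquad S(x,z)=\sigma(x+z)-\sigma(x).
\end{equation}
The generator of this system is
\begin{equation}\label{e:gen}
\LL=\tfrac12\sigma\sigma^T:\nabla_x^2+\sigma S^T:\nabla_x\nabla_z+\tfrac12SS^T:\nabla_z^2 .
\end{equation}
For $0<r\le1/N_0$ let $j(r)$ be the largest $j$ with $N_jr\le1$.

The following heuristic is not used in the proofs, but it explains them. Suppose that
$|Z|\approx r$ in \eqref{e:example}, and let $j=j(r)$. The modes that matter are those with
index $i$ a little below $j$, and mode $i$ contributes about
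$-\theta^iZ_2\sin(N_iX_2)\,dW_1$ to $dZ_1$. Its phase mixes in time $N_i^{-2}$, whereas $Z$
changes in time $\theta^{-2j}$. Sampled between these two scales, the martingales
$\int\sin(N_iX_2)\,dW_1$ look like independent Brownian motions. We therefore expect the
homogenized equation
$$dZ_1=c\,\theta^jZ_2\,dB_1,\qquad dZ_2=c\,\theta^jZ_1\,dB_2 ,$$
whose solutions grow exponentially at a rate of order $\theta^{2j}$. The time needed to pass
through all scales should then be of order $\sum_j\theta^{-2j}\log(N_{j+1}/N_j)$. When this sum
is finite, $Z$ can leave the origin.

\section{Statement of Main Results}\label{sec:results}

For $p=1,2$ define
$$I_p(\rho)=\int_0^1\frac{r\,(\log(1/r))^{p-1}}{\rho(r)^2}\,dr .$$
We consider three classes of matrices: diagonal matrices with positive entries, positive
multiples of the identity (scalar matrices), and orthogonal matrices. We take $p=2$ for the
scalar and orthogonal classes in dimension two, and $p=1$ otherwise.

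\begin{theorem}\label{t:non}
Let $d\ge2$, fix one of the three classes, and assume that $I_p(\rho)<\infty$. For every
$\eta\in(0,1)$ there is a periodic $\sigma$, with values in that class, such that
$$|\sigma(x)-I|\le\eta,\qquad|\sigma(x)-\sigma(y)|\le\rho(|x-y|)\qquad\forall x,y\in\R^d,$$
and such that the following hold for every starting point.
\begin{enumerate}
\item[(i)] Equation \eqref{e:main} has a solution, and the law of $(X,W)$ is unique.
\item[(ii)] For every $m$ there are solutions $X^1,\dots,X^m$, with the same starting point,
filtration and Brownian motion, such that almost surely $X^i_t\ne X^k_t$ for all $t>0$ and all
$i\ne k$.
\item[(iii)] For every solution, every $t>0$ and every measurable function $\Psi$ of the path
$W$, we have $\PP(X_t=\Psi(W))=0$. In particular there is no strong solution on any time
interval.
\end{enumerate}
\end{theorem}

The next result shows that the condition on $\rho$ is exact in each class. Up to technical
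hypotheses it is due to Watanabe and Yamada \cite{WY}. We include the short proof so that both
directions are established under the same assumptions.

\begin{theorem}\label{t:uni}
Let $\sigma$ be bounded, with $|\sigma(x)-\sigma(y)|\le L\rho(|x-y|)$ for some $L$. Pathwise
uniqueness holds for \eqref{e:main} if $I_1(\rho)=\infty$. It also holds if $d=2$, $\sigma$ is
scalar or orthogonal, and $I_2(\rho)=\infty$.
\end{theorem}

\begin{remark}
Suppose that $\rho(r)=r(\log(1/r))^\beta$ near zero. Then $\rho$ guarantees pathwise uniqueness
for uniformly elliptic equations in $d\ge2$ exactly when $\beta\le1/2$. For scalar or orthogonal
coefficients in the plane it does so exactly when $\beta\le1$. All of these moduli imply
H\"older continuity of every order below one.
\end{remark}

\begin{remark}
When $\sigma$ is orthogonal, every solution is itself a Brownian motion, so Theorem \ref{t:non}
gives an almost Lipschitz analogue of Tanaka's equation. In every class, (iii) shows that no
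numerical scheme which is a function of $W$ converges to $X_t$ in probability.
\end{remark}

Our last result concerns additive noise. Let $\CC^s$ be the periodic Besov space
$B^s_{\infty,\infty}$, which is the H\"older space $C^s$ when $s>0$ is not an integer. Pathwise
uniqueness holds for every bounded measurable drift \cite{Ver}. In one dimension it persists for
drifts in $\CC^{-\epsilon}$ with $\epsilon<1/2$, as shown by Bass and Chen \cite{BC}, who define
the drift term by approximation, as we do. In contrast with \cite{HR}, the drift below does not
depend on time, and it belongs to all the spaces $\CC^{-\epsilon}$ at once.

\begin{theorem}\label{t:add}
For every $d\ge2$ there is a vector field $b\in\bigcap_{\epsilon>0}\CC^{-\epsilon}$ with the
following property. For every $x$ and $m$ there are $m$ continuous adapted processes, almost
surely pairwise distinct at all positive times, and one Brownian motion $W$, such that each of
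the processes satisfies
$$X_t=x+W_t+\lim_{n\to\infty}\int_0^tb_n(X_s)\,ds\qquad\mbox{in }L^2(\PP),$$
for every $t$ and every sequence of smooth periodic $b_n$ converging to $b$ in $\CC^{-1/4}$.
\end{theorem}

\section{Preliminary Results}\label{sec:prelim}

We begin with the inequality which makes the homogenized separation grow.

\begin{lemma}\label{l:psi}
In all cases $|\psi(z)-\log|z||\le\frac12$, and $\nabla\psi$ is smooth away from zero and
homogeneous of degree $-1$. In all cases except (d),
\begin{equation}\label{e:psi}
\sum_kz_k^2\,M_kM_k^T:\nabla^2\psi(z)\ge\tfrac13 .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from $\frac12|z|^4\le z_1^4+z_2^4\le|z|^4$ in the plane. In cases
(a) and (e) the left side of \eqref{e:psi} is
$$
z_1^2\partial_2^2\psi+z_2^2\partial_1^2\psi
=\frac16\left(\frac{2(z_1^2-z_2^2)^2}{|z|^4}+\frac{8z_1^2z_2^2}{z_1^4+z_2^4}\right)
\ge\frac{(z_1^2-z_2^2)^2+4z_1^2z_2^2}{3|z|^4}=\frac13 .
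$$
In case (b) it is $|z|^2\Delta\psi=d-2$. In case (c) we have $M_kM_k^T=I-e_k\otimes e_k$, and
the left side is $2\sum_kz_k^4/|z|^4\ge2/3$.
\end{proof}

Let $K_0=\sup_{z\ne0}|z|^2\sum_k|M_kM_k^T:\nabla^2\psi(z)|$. We now fix $\theta\in(1,2)$ close
to one, and an integer $j_0$, such that
\begin{equation}\label{e:theta}
\sum_{i=0}^{j_0}\theta^{-2i}\ge46+66K_0 ,
\end{equation}
and we put $r_0=1/N_{j_0}$. From now on $C$ denotes a constant depending only on $d$ and on the
case. It is important that $C$ does not depend on the frequencies $N_j$. We always take $N_0$
large enough that $A\le1$ and $|F|\le1/2$.

Write $D(x,z)=F(x+z)-F(x)$, and let $Q(z)$ be the average of $DD^T$ over the torus in $x$. By
orthogonality of the Fourier modes,
$$Q(z)=\sum_kq(z_k)M_kM_k^T,\qquad q(s)=\sum_ia_i^2\bigl(1-\cos(N_is)\bigr).$$
This is the homogenized covariance of $Z$. Define also
$$B(r)=\sum_ia_i\min(N_ir,2).$$

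\begin{lemma}\label{l:inc}
We have $|\sigma-I|\le CA$. For $0<r=|z|\le1/N_0$ and $j=j(r)$,
\begin{equation}\label{e:inc}
B(r)\le Cr\theta^j,\qquad|D|+|S|\le CB(r),\qquad|S-D|\le CAB(r).
\end{equation}
If moreover $r\le r_0$, then
\begin{equation}\label{e:Q}
Q(z)\ge\theta^{2j}r^2I\quad\mbox{in case (d)},\qquad
Q(z):\nabla^2\psi(z)\ge\theta^{2j}\quad\mbox{in the other cases}.
\end{equation}
\end{lemma}

\begin{proof}
Since $1/N_{j+1}<r$ and $a_{i+1}\le a_i/2$,
$$B(r)\le r\sum_{i\le j}\theta^i+2\sum_{i>j}a_i\le\frac{r\theta^{j+1}}{\theta-1}+4r\theta^{j+1}.$$
The bound on $D$ is immediate from \eqref{e:f}. The coefficient $\sigma$ is a smooth function of
$F$, equal to $I$ at $F=0$, whose derivative at $F=0$ is the identity map. As $|F|\le CA$, it
follows that $|\sigma-I|\le CA$ and $|S-D|\le CA|D|$. This proves \eqref{e:inc}.

Let $\Lambda_j=\sum_{i\le j}\theta^{2i}$. For $|s|\le r$, the inequality
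$|1-\cos u-u^2/2|\le u^4/24$ gives
$$
\bigl|q(s)-\tfrac12\Lambda_js^2\bigr|
\le\frac1{24}\sum_{i\le j}\theta^{2i}N_i^2r^4+2\sum_{i>j}a_i^2
\le\Bigl(\frac2{45}+\frac{32}3\Bigr)\theta^{2j}r^2\le11\,\theta^{2j}r^2 .
$$
If $r\le r_0$ then $j\ge j_0$, so $\Lambda_j\ge(46+66K_0)\theta^{2j}$ by \eqref{e:theta}. In
case (d) we obtain $Q=(q(z_1)+q(z_2))I\ge(\frac12\Lambda_j-22\theta^{2j})r^2I$. In the other
cases Lemma \ref{l:psi} gives $Q:\nabla^2\psi\ge\frac16\Lambda_j-11K_0\theta^{2j}$. Both bounds
imply \eqref{e:Q}.
\end{proof}

The frequencies can be fitted to any modulus allowed in Theorem \ref{t:non}.

\begin{lemma}\label{l:freq}
If $I_p(\rho)<\infty$, then the $N_j$ can be chosen, with $N_0$ as large as we wish, so that
$|S(x,z)|\le\rho(|z|)$ for all $x,z$, and
\begin{equation}\label{e:sum}
\sum_{j\ge0}\theta^{-2j}(\log N_{j+1})^p<\infty .
\end{equation}
\end{lemma}

\begin{proof}
The function $\lambda(t)=(e^t\rho(e^{-t}))^2$ is continuous and nondecreasing, and
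$I_p(\rho)=\int_0^\infty t^{p-1}\lambda(t)^{-1}dt$. Hence $\lambda(t)\to\infty$. For a constant
$K$ to be chosen, and a large integer $N$, put
$$t_j=\min\{t\ge0:\lambda(t)\ge K^2\theta^{2j}\},\qquad N_j=N4^j\lceil e^{t_j}\rceil .$$
Then $N_{j+1}\ge4N_j$. Since $t_j>t$ implies $\theta^{-2j}<K^2/\lambda(t)$,
$$
\sum_j\theta^{-2j}t_j^p=p\int_0^\infty t^{p-1}\sum_{j:\,t_j>t}\theta^{-2j}\,dt
\le\frac{pK^2}{1-\theta^{-2}}\,I_p(\rho).
$$
As $\log N_j\le\log(2N)+j\log4+t_j$, we obtain \eqref{e:sum}.

If $0<r=|z|\le1/N_0$ and $j=j(r)$, then $r\le e^{-t_j}$, so $\rho(r)\ge Kr\theta^j$, whereas
$|S|\le Cr\theta^j$ by \eqref{e:inc}. If $r>1/N_0$, then $\rho(r)\ge\rho(1/N_0)\ge K/N_0$,
whereas $|S|\le CA\le2C/N_0$. It suffices to take $K=2C$.
\end{proof}

We next solve the Poisson equation which removes the oscillations from $DD^T$.

\begin{lemma}\label{l:poisson}
There is a real matrix-valued function $\chi\in C^2(\R^d\times\R^d)$, periodic in $x$, with
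\begin{equation}\label{e:cell}
-\Delta_x\chi(x,z)=D(x,z)D(x,z)^T-Q(z).
\end{equation}
With $r=|z|$ and $B=B(r)$, it satisfies
\begin{equation}\label{e:chi}
\begin{gathered}
|\nabla_x^2\chi|\le CB^2,\qquad|\nabla_x\nabla_z\chi|\le CAB,\qquad|\nabla_x\chi|\le CrAB,\\
|\nabla_z^l\chi|\le CA^2r^{2-l}\quad(l=0,1,2).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ and $\zeta$ range over the frequencies $\pm N_je_k$. For such a frequency put
$a_\xi=a_j$ and $c_\xi(z)=\frac12a_\xi(e^{i\xi\cdot z}-1)M_k$, so that
$D=\sum_\xi c_\xi(z)e^{i\xi\cdot x}$. Define
$$\chi(x,z)=\sum_{\xi+\zeta\ne0}\frac{c_\xi(z)c_\zeta(z)^T}{|\xi+\zeta|^2}\,e^{i(\xi+\zeta)\cdot x}.$$
Let $n=\max(|\xi|,|\zeta|)$. By lacunarity, $\frac34n\le|\xi+\zeta|\le2n$ whenever
$\xi+\zeta\ne0$. With $\mu_\xi=a_\xi\min(|\xi|r,2)$ we have
$$|c_\xi|\le C\mu_\xi,\qquad|\nabla c_\xi|\le Ca_\xi|\xi|,\qquad|\nabla^2c_\xi|\le Ca_\xi|\xi|^2 .$$
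Thus each term of the series, and each of its derivatives of order at most two, is bounded by
$Ca_\xi a_\zeta$. So $\chi$ is $C^2$. It is real by the symmetry
$(\xi,\zeta)\to(-\xi,-\zeta)$, and it solves \eqref{e:cell} because the omitted terms of $DD^T$
add up to $Q$.

Now use $\mu_\xi\le a_\xi nr$ where needed. Up to a constant and the exchange of $\xi$ and
$\zeta$, the contribution of one term is at most $\mu_\xi\mu_\zeta$ to $\nabla_x^2\chi$, at most
$a_\xi\mu_\zeta$ to $\nabla_x\nabla_z\chi$, at most $ra_\xi\mu_\zeta$ to $\nabla_x\chi$, and at
most $r^{2-l}a_\xi a_\zeta$ to $\nabla_z^l\chi$. Since $\sum a_\xi=2dA$ and $\sum\mu_\xi=2dB$,
summation gives \eqref{e:chi}.
\end{proof}

Two propositions carry the proof of Theorem \ref{t:non}. The first says that, after a
correction, $\LL$ acts on functions of $z$ like the homogenized generator
$\frac12Q:\nabla^2$, with an error that is small on all scales simultaneously. For
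$\Phi\in C^4(\R^d\setminus\{0\})$ define
$$H=\tfrac12(\Delta\Phi)I\quad\mbox{in case (d)},\qquad H=\nabla^2\Phi\quad\mbox{in the other cases},$$
and let $[H](z)=\sum_{l=0}^2|z|^{2+l}|\nabla^lH(z)|$.

\begin{prop}\label{p:hom}
The function $U(x,z)=\Phi(z)+\chi(x,z):H(z)$ satisfies, for $0<|z|\le1/N_0$,
$$|U-\Phi|\le CA^2[H],\qquad\bigl|\LL U-\tfrac12Q:H\bigr|\le CA\,\theta^{2j(|z|)}[H].$$
\end{prop}

The second says that two solutions never meet, and that they separate in a time which is
bounded independently of their initial distance.

\begin{prop}\label{p:sep}
Assume \eqref{e:sum}, and let $N_0$ exceed a constant depending only on $d$. There is a function
$T$ on $(0,r_0]$, with $T(r)\to0$ as $r\to0$, such that every solution of \eqref{e:pair} has the
following properties.
\begin{enumerate}
\item[(i)] Almost surely, if $Z_s\ne0$ for some $s$, then $Z_t\ne0$ for all $t\ge s$.
\item[(ii)] If $Z_0=z$ with $0<|z|<r\le r_0$, then $\tau_r=\inf\{t:|Z_t|\ge r\}$ satisfies
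$\E\tau_r\le T(r)$.
\end{enumerate}
\end{prop}

\section{Proof of Propositions \ref{p:hom} and \ref{p:sep}}\label{sec:props}

\subsection{Proof of Proposition \ref{p:hom}}

Write $r=|z|$, $B=B(r)$ and $j=j(r)$. The first estimate follows from $|\chi|\le CA^2r^2$.

In case (d) the matrix $S$ is a multiple of a rotation, so $SS^T$ is a multiple of $I$. Hence
$\LL\Phi=\frac12SS^T:H$ in all five cases, and \eqref{e:inc} gives
\begin{equation}\label{e:first}
\bigl|\LL\Phi-\tfrac12DD^T:H\bigr|\le CAB^2|H| .
\end{equation}
For the corrector we use \eqref{e:gen}, together with $|\sigma\sigma^T-I|\le CA$ and
$|S|\le CB$, to obtain
\begin{align*}
\bigl|\LL(\chi:H)-\tfrac12\Delta_x\chi:H\bigr|
&\le CA|\nabla_x^2\chi||H|+CB\bigl(|\nabla_x\nabla_z\chi||H|+|\nabla_x\chi||\nabla H|\bigr)\\
&\quad+CB^2\bigl(|\nabla_z^2\chi||H|+|\nabla_z\chi||\nabla H|+|\chi||\nabla^2H|\bigr).
\end{align*}
By \eqref{e:chi} the right side is at most $CAB^2r^{-2}[H]$. We add this to \eqref{e:first}.
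The Poisson equation \eqref{e:cell} turns the two main terms into $\frac12Q:H$, and
$B^2r^{-2}\le C\theta^{2j}$ by \eqref{e:inc}. \qed

\subsection{Proof of Proposition \ref{p:sep}}

The test functions below are $C^2$ for $z\ne0$ and periodic in $x$. We apply the It\^o formula
only while $Z$ stays in a closed annulus, so the stochastic integrals are martingales.

\emph{Proof of (i).} Apply Proposition \ref{p:hom} with $\Phi=\psi$, and call the resulting
function $U_0$. In case (d) we have $H=0$ and $\LL U_0=0$. In the other cases $[H]\le C$, and
\eqref{e:Q} gives $\LL U_0\ge(\frac12-CA)\theta^{2j}$. Therefore, if $N_0$ is large,
$$\LL U_0\ge0,\qquad|U_0-\log|z||\le1\qquad\mbox{for }0<|z|\le r_0 .$$
Fix a time $s$ and an integer $n$, and work on the event $\{1/n<|Z_s|<r_0\}$. For $\delta<1/n$
let $\tau$ be the first time after $s$ at which $|Z|$ equals $\delta$ or $r_0$. The process
$U_0(X_{t\wedge\tau},Z_{t\wedge\tau})$, $t\ge s$, is a submartingale. Since $r_0\le1$,
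$$-\log n-1\le1+(\log\delta)\,\PP\bigl(\tau\le t,\ |Z_\tau|=\delta\,\big|\,\mathcal F_s\bigr).$$
Let $t\to\infty$ and then $\delta\to0$. We find that, almost surely on this event, $|Z|$ does
not reach $0$ before it reaches $r_0$. This holds simultaneously for all $n$ and all rational
$s$. A continuous path which is nonzero at some time and vanishes later would violate it, for a
rational $s$ just before the first such zero.

\emph{Proof of (ii).} Define $\omega(t)=\theta^{-2j(e^t)}$ for $t\le-\log N_0$, and
$\omega(t)=1$ for larger $t$. This step function is nondecreasing, and its jumps are more than
one unit apart, so $\omega(t+1)\le4\omega(t)$. By \eqref{e:sum},
\begin{equation}\label{e:int}
\int_{-\infty}^0|t|^{p-1}\omega(t)\,dt\le(\log N_0)^p+\sum_j\theta^{-2j}(\log N_{j+1})^p<\infty .
\end{equation}
Let $w$ be the convolution of $\omega$ with a fixed smooth probability density supported in
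$[-\frac12,\frac12]$. Then $w'\ge0$. If $0<|z|\le r_0$ and $j=j(|z|)$, the bound
$|\psi(z)-\log|z||\le\frac12$ gives
\begin{equation}\label{e:w}
w(\psi(z))\ge\tfrac14\theta^{-2j},\qquad|w^{(l)}(\psi(z))|\le C\theta^{-2j}\quad(0\le l\le3).
\end{equation}
We take
$$\Phi(z)=G(\psi(z)),\qquad G(t)=\int_{-\infty}^t(t-s)^{p-1}w(s)\,ds .$$
By \eqref{e:int}, $G$ is finite and $G(t)\to0$ as $t\to-\infty$. In case (d) we have $G''=w$,
and hence
$$H=\frac{w(\psi)}{2|z|^2}\,I .$$
In the other cases $G'=w$, and
$$H=w(\psi)\nabla^2\psi+w'(\psi)\nabla\psi\otimes\nabla\psi ,$$
where the last term contributes a nonnegative amount to $Q:H$. In all cases \eqref{e:Q} and
\eqref{e:w} yield
$$Q:H\ge\theta^{2j}w(\psi)\ge\tfrac14,\qquad[H]\le C\theta^{-2j}.$$
Let $U$ be the function given by Proposition \ref{p:hom}. If $N_0$ is large, then
\begin{equation}\label{e:lyap}
\LL U\ge\tfrac18-CA\ge\tfrac1{10},\qquad|U|\le G(\psi)+C\theta^{-2j}\qquad\mbox{for }0<|z|\le r_0 .
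\end{equation}
Put $T(r)=20\sup\{|U(x,z)|:x\in\R^d,\ 0<|z|\le r\}$. By \eqref{e:lyap}, $T(r)\to0$ as $r\to0$.

For $\delta<|Z_0|$ let $\tau^\delta=\inf\{t:|Z_t|\le\delta\}$. The It\^o formula and
\eqref{e:lyap} give
$$\E\bigl(t\wedge\tau_r\wedge\tau^\delta\bigr)\le T(r).$$
By (i), $\tau^\delta\to\infty$ almost surely as $\delta\to0$. Monotone convergence completes the
proof. \qed

\section{Proof of Main Theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{t:non}}

We first treat any one of the cases (a)--(e). Choose the frequencies by Lemma \ref{l:freq}, with
$N_0$ so large that $|\sigma-I|\le\eta$ and Proposition \ref{p:sep} applies.

\emph{Proof of (i).} For a bounded continuous coefficient with $\sigma\sigma^T$ uniformly
positive definite, a solution exists and the law of $X$ is unique \cite[Chs.~6, 7]{SV}.
Moreover $W_t=\int_0^t\sigma(X_s)^{-1}dX_s$ is a limit in probability of Riemann sums in $X$, so
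the law of $(X,W)$ is also unique.

\emph{Proof of (ii).} Consider the system for $(X^1,\dots,X^m,W)$ formed by $m$ copies of
\eqref{e:main} with a common Brownian motion. Its coefficients are bounded and continuous.
Hence it has a weak solution from every initial point, the laws of solutions with bounded
initial points are tight, and every weak limit of solutions is a solution \cite[Ch.~6]{SV}.

Take solutions $(X^{1,n},\dots,X^{m,n},W^n)$ with $X^{i,n}_0=x+(i/n)e_1$, and let
$(X^1,\dots,X^m,W)$ be a weak limit along a subsequence. All the $X^i$ start at $x$. Fix
$i\ne k$, $t>0$ and $r\le r_0$. For large $n$, Proposition \ref{p:sep}(ii) and Markov's
inequality give
$$\PP\Bigl(\sup_{s\le t}|X^{i,n}_s-X^{k,n}_s|<r\Bigr)\le\frac{T(r)}t .$$
The event is open in path space, so the same bound holds for the limit. Letting $r\to0$, we see
that $X^i$ and $X^k$ coincide on $[0,t]$ with probability zero. Thus, almost surely, they differ
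at arbitrarily small times. By Proposition \ref{p:sep}(i) they differ at all positive times.

\emph{Proof of (iii).} By (ii) the $m$ events $\{X^i_t=\Psi(W)\}$ are disjoint up to null sets.
By (i) each has probability $\PP(X_t=\Psi(W))$. This probability is therefore at most $1/m$, for
every $m$.

It remains to match cases with classes. For $d=2$ we use (a) for the diagonal class and (d) for
the other two. For $d\ge3$ case (b) is both scalar and diagonal. For the orthogonal class we use
(c) in the first three coordinates and the identity in the others. The additional coordinates
are independent Brownian motions common to all the solutions, so (ii) persists, and the proofs
of (i) and (iii) are unchanged. \qed

\subsection{Proof of Theorem \ref{t:uni}}

Let $Z$ be the difference of two solutions with the same starting point and the same noise, and
let $\epsilon>0$. The function
$$h_\epsilon(u)=\int_0^u\bigl(\rho(\sqrt v)+\epsilon\bigr)^{-2}dv$$
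is concave and $C^1$, with bounded derivative. The It\^o--Tanaka formula gives
$$\E h_\epsilon(|Z_t|^2)\le\E\int_0^th_\epsilon'(|Z_s|^2)\,|S(X_s,Z_s)|^2\,ds\le L^2t .$$
If $I_1(\rho)=\infty$, then $h_\epsilon(u)\uparrow\infty$ as $\epsilon\downarrow0$ for each
$u>0$. Hence $Z_t=0$ almost surely.

Now let $d=2$. A continuous orthogonal $\sigma$ has constant determinant. So, in both the scalar
and the orthogonal case, $S$ is a multiple of an orthogonal matrix and $SS^T=\frac12|S|^2I$. The
function
$$\Phi_\epsilon(z)=\int_0^{|z|}\frac{s\log(|z|/s)}{(\rho(s)+\epsilon)^2}\,ds$$
is $C^2$, its gradient grows at most linearly, and
$\Delta\Phi_\epsilon=(\rho(|z|)+\epsilon)^{-2}$. Therefore $\E\Phi_\epsilon(Z_t)\le L^2t/4$. If
$I_2(\rho)=\infty$, then $\Phi_\epsilon(z)\uparrow\infty$ for each $z\ne0$, and again $Z_t=0$
almost surely. \qed

\subsection{Proof of Theorem \ref{t:add}}

We run the transformation of Zvonkin \cite{Zv} backwards. We use two standard facts \cite{BCD}:
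multiplication by a $C^\alpha$ function is bounded on $\CC^s$ for $|s|<\alpha<1$, and
$\mathcal R=(1-\frac12\Delta)^{-1}$ maps $\CC^s$ boundedly into $\CC^{s+2}$. It follows that
composition with a $C^{1+\alpha}$ diffeomorphism of the torus is bounded on $\CC^{-\epsilon}$
for $0<\epsilon<\alpha$. Indeed, an element of $\CC^{-\epsilon}$ can be written as
$h_0+\nabla\cdot h_1$ with $h_0,h_1\in C^{1-\epsilon}$, and one applies the chain rule.

Let $d=2$; in higher dimensions we adjoin an identity block to $\sigma$ and to the map $v$
below, and nothing else changes. Take $\sigma$ from case (e), with $\rho(r)=r\log(e+1/r)$, for
which $I_1(\rho)<\infty$. Then $\sigma$ and $f$ belong to $C^\alpha$ for all $\alpha<1$. Put
$\Gamma=\sigma\sigma^T$. The $C^{3/4}$ norm of $\sigma$ is bounded independently of $\eta$, so
by interpolation $\|\Gamma-I\|_{C^{1/2}}$ is small when $\eta$ is small.

Let $g$ be a periodic primitive of $f$, and set
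$$v(y)=y-\bigl(g(y_2),g(y_1)\bigr).$$
Then $\nabla v=I-F=\sigma^{-1}$. Since $|F|\le\frac12$, the map $v$ is a diffeomorphism of
$\R^d$ and of the torus, of class $C^{1+\alpha}$ for all $\alpha<1$. We may therefore define
$b\in\bigcap_{\epsilon>0}\CC^{-\epsilon}$, componentwise, by
$$b\circ v=\tfrac12\Gamma:\nabla^2v .$$

Let $Y$ solve \eqref{e:main} from $v^{-1}(x)$. We claim that, for $h\in\CC^{1/4}$,
\begin{equation}\label{e:occ}
\Bigl\|\int_0^th(Y_s)\,ds\Bigr\|_{L^2(\PP)}\le C(1+t)\|h\|_{\CC^{-1/4}} .
\end{equation}
For small $\eta$ the map
$\phi\mapsto\mathcal Rh+\frac12\mathcal R((\Gamma-I):\nabla^2\phi)$ is a contraction on both
$\CC^{9/4}$ and $\CC^{7/4}$. Its fixed point is a $C^2$ solution of
$\phi-\frac12\Gamma:\nabla^2\phi=h$, with $\|\phi\|_{C^1}\le C\|h\|_{\CC^{-1/4}}$. The It\^o
formula gives
$$\int_0^th(Y_s)\,ds=\phi(Y_0)-\phi(Y_t)+\int_0^t\phi(Y_s)\,ds+\int_0^t\nabla\phi(Y_s)\cdot\sigma(Y_s)\,dW_s,$$
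and \eqref{e:occ} follows.

Let $v_n$ be mollifications of $v$, so that $v_n-v\to0$ in $\CC^{7/4}$, and put
$h_n=\frac12\Gamma:\nabla^2v_n$. Then
$$v_n(Y_t)=v_n(Y_0)+\int_0^t(\nabla v_n\,\sigma)(Y_s)\,dW_s+\int_0^th_n(Y_s)\,ds ,$$
and $\nabla v_n\,\sigma\to I$ uniformly. Thus $X=v(Y)$ satisfies
$X_t=x+W_t+\lim_n\int_0^th_n(Y_s)\,ds$ in $L^2(\PP)$. If the $b_n$ are smooth and converge to $b$
in $\CC^{-1/4}$, then $b_n\circ v-h_n$ belongs to $\CC^{1/4}$ and tends to zero in $\CC^{-1/4}$.
By \eqref{e:occ} we may replace $h_n(Y_s)$ by $b_n(X_s)$ in the limit.

Finally, the proof of Theorem \ref{t:non}(ii) covers case (e) and provides $m$ solutions $Y^i$
with a common $W$ which are distinct at all positive times. As $v$ is injective, the processes
$v(Y^i)$ have the required properties. \qed

\section{Conclusions and Future Work}\label{sec:conc}

By homogenizing the difference of two solutions on all scales at once, we have determined which
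moduli of continuity give pathwise uniqueness for elliptic equations in two or more dimensions.
In summary:
\begin{itemize}
\item Uniform ellipticity does not improve the Watanabe--Yamada condition \eqref{e:WY}. In
particular no H\"older exponent below one is sufficient.
\item The same condition is exact for scalar and for orthogonal coefficients when $d\ge3$. In
the plane the exact condition for these classes has one additional logarithm.
\item With additive noise, pathwise uniqueness can fail for a time-independent drift that lies
in every space of negative H\"older regularity.
\end{itemize}

The following questions are not answered here.
\begin{itemize}
\item The drift in Theorem \ref{t:add} is not constructed as a gradient. For the Langevin
equation of \cite{PS}, with a potential having infinitely many scales, the compressible
Kraichnan model \cite{GV} suggests that the critical H\"older exponent of the potential depends
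on the dimension.
\item Theorem \ref{t:non}(iii) shows that the conditional law of $X_t$ given $W$ has no atoms.
We do not know whether it has a density.
\item When pathwise uniqueness does hold, the same mechanism should limit the accuracy of
numerical methods that sample $W$ at finitely many times. It would be useful to have sharp lower
bounds of this kind.
\end{itemize}

\end{document}
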